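\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\NN}{\mathcal N}
\newcommand{\WW}{\mathcal W}
\newcommand{\BB}{\mathcal B}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cp}{cap}

\begin{document}

\title[Cubic volume growth without curvature decay.]{On Ricci flat four-manifolds with cubic volume growth and no curvature decay.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Minerbe proved that a hyperk\"ahler four-manifold with uniform volume growth of order $\nu\in[3,4)$ is ALF if its curvature satisfies a weighted $L^2$ bound. We treat all Ricci flat four-manifolds with uniform volume growth of order $\nu\in(2,4)$, with no assumption on curvature, holonomy or topology. The energy may be infinite, but we show that it has bounded Newtonian potential, which is optimal. Outside a sparse family of bounded pieces the manifold is fibered by circles, and it has a unique cone at infinity, a finite quotient of $\R^3$.
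\end{abstract}

\maketitle

\section*{Introduction.}

This paper deals with complete Ricci flat four-manifolds $(M,g)$ whose volume grows at the same rate around every point: for some $0<A\le B$,
\begin{equation}\tag{$V_\nu$}
A t^\nu\le \vol B(x,t)\le B t^\nu\qquad\text{for all } x\in M,\ t\ge1 .
\end{equation}
We write $r$ for the distance to a fixed point $o$, and we call $\int_M|\Rm|^2$ the energy.

When $\nu=4$, the energy is automatically finite \cite{CN} and $M$ is ALE \cite{BKN}. The next case was studied by V.~Minerbe \cite{Min}. He assumed that $3\le\nu<4$, that $g$ is hyperk\"ahler and that $\int|\Rm|^2r^{4-\nu}<\infty$. He concluded that $\nu=3$ and that $M$ is ALF: its end is a circle fibration over an ALE end modelled on $\R^3/\Gamma$.

This theorem has been widely extended. Hyperk\"ahler ends were classified by G.~Chen and X.~Chen \cite{ChCh} under faster than quadratic curvature decay, and by S.~Sun and R.~Zhang \cite{SZ} under finite energy. X.~Chen and Y.~Li \cite{XCL} treated asymptotically flat ends with controlled holonomy. Recently, M.~Li and R.~Zhang classified the cones at infinity and the asymptotic models of all Ricci flat four-manifolds of finite energy, in \cite{LZ} and its companion paper. T.~Ozuch \cite{Oz} proved that the energy is finite exactly when $b_2(M)$ is.

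The Ricci flat manifolds described in these works all have finite energy, hence quadratic curvature decay \cite{CT}. But $(V_3)$ does not imply finite energy: it holds on some of the manifolds of infinite topological type built by M.~Anderson, P.~Kronheimer and C.~LeBrun \cite{AKL}. Moreover, Ricci flat four-manifolds of infinite energy can have many cones at infinity, as K.~Hattori showed \cite{Hat}. Our purpose is to remove both the curvature assumption and the hyperk\"ahler assumption from Minerbe's theorem.

\begin{thm*}
Let $(M^4,g)$ be a complete, connected, oriented Ricci flat manifold which is not flat and satisfies $(V_\nu)$ with $2<\nu<4$. Then $\nu=3$. Moreover, there are a constant $C=C(A,B)$ and a nonempty discrete set $P\subset M$ such that the following holds, with $\rho=1+d(\cdot,P)$.
\begin{enumerate}
\item We have $|\Rm|\le C\rho^{-2}$ wherever $\rho\ge C$, and for every $x\in M$,
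$$\sum_{p\in P}\frac1{1+d(x,p)}+\int_M\frac{|\Rm|^2}{1+d(x,\cdot)}\le C .$$
\item There is an open set $\Omega\supset\{\rho\ge C\}$, whose complement has components of diameter at most $C$, with a Seifert circle fibration $\pi$ over a Riemannian three-orbifold $(Y,h)$. On $\Omega$,
$$g=V\,\pi^*h+V^{-1}\eta^2+\OO(\rho^{-\infty}).$$
Here $\eta$ is a connection form, defined up to sign, with constant period $\ell_\infty$ on the generic fibers, and $V$ is a function on $Y$ with $C^{-1}\le V\le C$. The mean of $|V-1|$ over $\Omega\cap B(o,R)$ tends to $0$ as $R\to\infty$, and for every $x\in M$,
$$\int_\Omega\frac{|\Rm_h|+|dV|^2+|d\eta|^2}{1+d(x,\cdot)}\le C .$$
\item There is a finite subgroup $\Gamma$ of $O(3)$ such that $(M,R^{-2}g,o)$ converges to $\R^3/\Gamma$ in the pointed Gromov--Hausdorff sense as $R\to\infty$, and $\vol B(o,R)\sim\frac{4\pi\ell_\infty}{3|\Gamma|}R^3$.
\end{enumerate}
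\end{thm*}

The symbol $\OO(\rho^{-\infty})$ denotes a tensor which, like each of its covariant derivatives, is $\OO(\rho^{-m})$ for every $m$. The flat case is elementary (Lemma \ref{flat}), and for nonorientable manifolds the theorem applies to the double cover.

The points of $P$ will be called \emph{cores}. Their number is comparable to the energy. When it is finite, $M\setminus\Omega$ is compact and we are in the setting of \cite{Min,LZ}. The new content is the case of infinitely many cores, together with the uniformity of the bounds. Note that Minerbe assumes $\int|\Rm|^2r<\infty$, whereas we prove that $\int|\Rm|^2(1+r)^{-1}$ is always finite. This weight is optimal (Proposition \ref{sharp}). The range of $\nu$ is optimal too, because of the ALG and ALE spaces. For $3\le\nu<4$, the equality $\nu=3$ also follows from the volume estimate of B.~Kong and X.~Zhu \cite{KZ}.

The theorem is not a classification. The examples of infinite energy that we know under $(V_3)$ are locally hyperk\"ahler, and we have not been able to decide whether there are others.

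The main difficulty is to count the cores. As in \cite{Min}, short geodesic loops give a circle action where the curvature is small. Near a core, on the other hand, no vector field is almost parallel. So a core consumes some of the entropy of the heat kernel, unless the gradient of the kernel is small there. The cores where this happens cannot be counted directly, but their capacity can be bounded. Since the bound holds at all points and all scales, potential theory turns it into a bound on their number. Once the cores are known to be sparse, most large spheres avoid them, and this allows us to identify the cone.

Section 1 contains examples. In Section 2 we build the circle action and define the cores. We count them in Section 3, which proves (1) and (2). Section 4 proves (3). Two independent lemmas are placed in appendices.

Throughout, $\Delta=\dv\nabla$ and $\omega_3=4\pi/3$. In Sections 2 and 3, the positive constants $c$ and $C$ depend only on $A$ and $B$.

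\section{Examples.}

\subsection{Flat models.}

For $\Theta\in SO(3)$ and $a>0$, let $F_{\Theta,a}$ be the quotient of $\R^3\times\R$ by the screw motion $(y,t)\mapsto(\Theta y,t+a)$.

\begin{lem}\label{flat}
If a complete oriented flat four-manifold satisfies $(V_\nu)$, then $\nu$ is an integer. If $\nu=3$, it is some $F_{\Theta,a}$, where $\Theta$ has finite order $q$ and $A\le\omega_3a\le\omega_3qa\le B$.
\end{lem}

\begin{proof}
A complete flat manifold is a flat vector bundle over a compact flat manifold, and its order of volume growth is the rank. Rank three gives $F_{\Theta,a}$, where $\vol B(x,t)\sim\omega_3at^3$. Let $x$ go to infinity in a direction of $\R^3$ fixed by no nontrivial power of $\Theta$. The pointed limit is $\R^4$ if $\Theta$ has infinite order, and $F_{\id,qa}$ if $\Theta$ has order $q$. This limit must satisfy $(V_3)$.
\end{proof}

\subsection{Infinitely many nuts.}

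Let $\Xi\subset\R^3$ be a set whose points are at mutual distance at least $1$, such that
\begin{equation}\label{xi}
\sup_{x\in\R^3}\ \sum_{p\in\Xi}\frac1{1+|x-p|}<\infty .
\end{equation}
Put $V=1+\frac12\sum_p|x-p|^{-1}$. The Gibbons--Hawking metric $Vdx^2+V^{-1}\eta^2$, with $d\eta=*dV$, becomes a complete hyperk\"ahler metric when one point (a nut) is added over each $p$ \cite{AKL}. By \eqref{xi}, $V$ is uniformly bounded once the term of the nearest point of $\Xi$ is removed. So the preimages of unit balls have volume and diameter between two positive constants, and $(V_3)$ holds. Thus the sparseness condition in the theorem is exactly the one which produces examples.

\begin{prop}\label{sharp}
For every positive nondecreasing unbounded function $\beta$, one of these manifolds satisfies $\int|\Rm|^2\beta(r)(1+r)^{-1}=\infty$.
\end{prop}

\begin{proof}
Take $R_j$ growing very fast, with $\beta(R_j/2)\ge2^j$. Let $\Xi_j$ be the part of the lattice $2^{j/3}R_j^{2/3}\mathbb Z^3$ lying in $\{R_j\le|x|\le2R_j\}$. It has about $2^{-j}R_j$ points. Apart from its point nearest to $x$, it contributes $\OO(2^{-j})$ to \eqref{xi}. So $\Xi=\bigcup\Xi_j$ satisfies \eqref{xi}.

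It remains to see that, for some $L$, the balls of radius $L$ around the nuts have energy bounded below. Otherwise, by $\epsilon$-regularity \cite{BKN}, a limit based at nuts would be flat. The generator of the circle action would converge to a bounded nonzero Killing field with a zero, which is impossible.
\end{proof}

One can also take for $\Xi$ a union of distant clusters, the $j$-th consisting of $j$ points evenly spread in a ball of radius $j$. Then $V$ does not tend to $1$ as $\rho\to\infty$. This is why the convergence in (2) is stated in the mean.

\section{Curvature radius and circle action.}

\subsection{Limits at unit scale.}

We use the following compactness theorem \cite{CN,And,BKN,CC}. Consider pointed complete Ricci flat four-manifolds whose unit balls have volume at least $A$. Then their unit balls have energy at most $C(A)$. Any sequence of them subconverges, in the pointed measured Gromov--Hausdorff sense, to a Ricci flat orbifold with isolated singularities. The convergence is smooth away from the points with nontrivial isotropy. In arguments by contradiction we let the manifold vary, so that the constants depend only on $A$ and $B$.

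\begin{lem}\label{parallel}
If the regular part of a ball in such a limit carries a nonzero parallel vector field, the ball is smooth and flat. In particular, a limit containing a line is a flat manifold.
\end{lem}

\begin{proof}
At a singular point, the field would give a nonzero vector fixed by a nontrivial group acting freely on $\Sph^3$. So the ball is smooth. It is locally the product of a line and a Ricci flat three-manifold, hence flat. A line gives a parallel field by the splitting theorem \cite{CC}.
\end{proof}

\begin{cor}
If a complete oriented Ricci flat four-manifold satisfies $(V_\nu)$ with $\nu>0$, then $\nu$ is an integer.
\end{cor}

\begin{proof}
Let the base point go to infinity along a ray. The limit contains a line and satisfies $(V_\nu)$. Apply Lemmas \ref{parallel} and \ref{flat}.
\end{proof}

From now on $M$ is as in the theorem, so $\nu=3$. The curvature radius
$$r_c(x)=\sup\{s>0:\ |\Rm|\le s^{-2}\text{ on }B(x,s)\}$$
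is finite and $1$-Lipschitz. Elliptic estimates on local covers give $|\nabla^k\Rm|\le C_kr_c^{-2-k}$. If $r_c(x_i)\to\infty$, then $(M,x_i)$ subconverges smoothly to one of the models of Lemma \ref{flat}.

We will also use the Poincar\'e inequality on balls \cite{Bus} and the Green function $G$. By \cite{LY}, $G(x,y)$ is comparable to $d(x,y)^{-1}+d(x,y)^{-2}$.

\subsection{The circle action.}

Collapsing theory \cite{CFG} provides a circle action where $r_c$ is large. We need bounds on all its derivatives, so we give a direct construction, which starts from the short loops of \cite{Min}.

\begin{prop}\label{action}
There are $s_0=s_0(A,B)$, an open set $\Omega$ with $\{r_c\ge2s_0\}\subset\Omega\subset\{r_c>s_0\}$, and a vector field $X$ on $\Omega$, defined up to sign, such that
\begin{equation}\label{X}
C^{-1}\le|X|\le C,\qquad|\nabla^kX|\le C_kr_c^{-k}.
\end{equation}
Its flow $\varphi_t$ is $1$-periodic. The isotropy groups have order at most $C$ and are generically trivial. If $r_c(x_i)\to\infty$ and $(M,x_i)\to F_{\Theta,a}$, then $X$ converges to $\pm qa\,\partial_t$.
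\end{prop}

\begin{proof}
In a model, a geodesic loop either corresponds to a power of the translation by $qa$, or has holonomy at distance at least $2\sin(\pi/q)\ge4A/B$ from the identity. Geodesic loops of bounded length persist uniquely under small perturbations of a flat metric. Hence, if $r_c(x)$ is large, among the geodesic loops at $x$ with holonomy within $A/B$ of the identity there is a shortest one, unique up to orientation, and the others are at least $3/2$ times as long. Call it the fundamental loop. Its length lies in $[c,C]$, and its holonomy tends to the identity as $r_c(x)\to\infty$. Because of these gaps, being fundamental is an open and closed condition in a continuous family of geodesic loops.

Put $s=r_c(x)$ and pull $g$ back to the ball $\hat B$ of radius $cs$ in $T_xM$. The fundamental loop defines a local isometry $\tau$ with $\exp_x\circ\tau=\exp_x$. By continuity, each segment $[w,\tau w]$ projects to a fundamental loop, so $d(w,\tau w)\le C$ on $\hat B$.

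Rescale by $s^{-1}$. The metric now has bounded derivatives of all orders in normal coordinates, and $\tau$ moves points by $\OO(s^{-1})$. Since $\tau(w)=\operatorname{Exp}_{\tau(0)}(d\tau_0w)$, we get first $d\tau_0-\id=\OO(s^{-1})$ and then $\tau-\id=\OO(s^{-1})$ in every $C^k$ norm.

The Levi-Civita connection trivializes the tangent bundle of the orthonormal frame bundle, with fiber $\R^4\oplus\mathfrak{so}(4)$. For $\xi$ in this space, let $E^{t\xi}$ be the flow of the corresponding constant vector field. These flows commute with $\tau$. By the inverse function theorem, for each frame $b$ there is a unique small $\xi(b)$ with
$$E^{\xi(b)}b=\tau b,$$
and $\xi=\OO(s^{-1})$ in every $C^k$ norm. By commutation and uniqueness, $\xi$ is constant along $t\mapsto E^{t\xi(b)}b$. So the vector field $\xi$ has time one flow $\tau$. It is $O(4)$-invariant and therefore descends to a vector field $X$ on $\hat B$.

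The value of $X$ at a point depends only on the oriented fundamental loop there, and it changes sign with the orientation. Thus $\pm X$ is defined on $M$ wherever $r_c$ is large, and its flow is $1$-periodic. Scaling back gives \eqref{X}. The last assertion of the proposition holds because the construction is continuous under smooth convergence. Let $\Omega$ be the union of the orbits meeting $\{r_c>3s_0/2\}$, with $s_0$ large.

If $\varphi_{1/j}$ fixes a point, we get a geodesic loop of length at most $|X|/j$. The injectivity radius is bounded below on $\Omega$, so $j\le C$. If $\varphi_{1/j}$ fixes an open set, this loop has holonomy $\id+\OO(r_c^{-1})$ by \eqref{X}. Since $|X|$ is close to the length of the fundamental loop, $j=1$.
\end{proof}

The orbits form a Seifert fibration $\pi:\Omega\to Y$. As $M$ is oriented, the isotropy groups act on the slices by rotations. For a tensor $T$ on $\Omega$, put $\bar T=\int_0^1\varphi_t^*T\,dt$.

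\begin{lem}[Averaging]\label{average}
If $|\nabla^kT|\le C_kr_c^{-k}$ along an orbit for all $k\ge0$, then $T-\bar T$ and $L_XT$ are $\OO(r_c^{-\infty})$ along it. When $T$ is a function, it is enough that $dT$ satisfy the hypothesis.
\end{lem}

\begin{proof}
A $1$-periodic function of $t$ with zero mean is bounded by the supremum of its $m$-th derivative. Apply this to $\nabla^k(\varphi_t^*T-\bar T)$. Its $m$-th derivative is $\nabla^k\varphi_t^*L_X^mT$, which is $\OO(r_c^{1-m})$ by \eqref{X}. Finally, $L_XT=L_X(T-\bar T)$.
\end{proof}

In particular, $X$ is a Killing field of $\bar g=g+\OO(r_c^{-\infty})$. Fix an invariant function $\chi:M\to[0,1]$ with bounded derivatives, supported in $\{r_c\ge2s_0\}$ and equal to $1$ on $\{r_c\ge4s_0\}$. On all of $M$, define
$$\ell=\chi|X|+1-\chi,\qquad v=\chi X/|X|,\qquad \Pi=g-v\otimes v .$$
The usual identities for Killing fields on Ricci flat manifolds hold up to errors $\OO((1+r_c)^{-\infty})$:
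\begin{equation}\label{killing}
\Delta\ell^2\simeq2\chi|\nabla X|^2,\qquad\dv(v\otimes v)\simeq-\nabla\log\ell .
\end{equation}

\subsection{The cores.}

The next lemma says that large values of $r_c$ cannot be almost minimal. Its proof uses the transgression of the Euler form, as in \cite{CT} and \cite[Section 4]{LZ}.

\begin{lem}\label{descent}
There is $\Lambda=\Lambda(A,B)\ge8s_0$ such that, if $s=r_c(y)\ge\Lambda$, then $r_c<s/2$ somewhere in $B(y,2\Lambda s)$.
\end{lem}

\begin{proof}
Suppose that $r_c\ge s/2$ on this ball, so that $\Delta\ell^2=2|\nabla X|^2+\OO(s^{-4})$ there. Let $\phi$ be a cutoff function supported in it, equal to $1$ on $B(y,\Lambda s)$, with $|\nabla\phi|^2+|\Delta\phi|\le C(\Lambda s)^{-2}$ \cite{CC}. Since $\ell$ is bounded and $|\nabla G|\le CG/d$, integration by parts gives $\int\phi\,G(y,\cdot)\Delta\ell^2\le C$. Hence
$$\int_{B(y,\Lambda s)}G(y,\cdot)|\nabla X|^2\le C+Cs^{-4}(\Lambda s)^2\le C .$$
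So there is $R\in[2s,\Lambda s/2]$ such that the annulus $\mathcal A=B(y,2R)\setminus B(y,R)$ satisfies $\int_{\mathcal A}|\nabla X|^2\le CR/\log\Lambda$.

The Euler form is a positive constant times $|\Rm|^2d\mathrm{vol}$. It is the differential of Chern's three-form of the unit field $v$. This form is even in $v$ and bounded by $C(|\nabla v|^3+|\Rm||\nabla v|)$. Integrate against the square of a cutoff function whose gradient is supported in $\mathcal A$. With Young's inequality and $|\nabla v|\le C|\nabla X|\le C/s$, we obtain
$$\int_{B(y,R)}|\Rm|^2\le C\int_{\mathcal A}\Big(\frac{|\nabla X|^3}R+\frac{|\nabla X|^2}{R^2}\Big)\le\frac C{s\log\Lambda}.$$
But $|\Rm|=s^{-2}$ at some point of $\bar B(y,s)$, and $|\nabla\Rm|\le Cs^{-3}$. By $(V_3)$, the left-hand side is at least $c/s$. This is absurd for large $\Lambda$.
\end{proof}

Iterating the lemma from any point $x$, we reach $\{r_c\le\Lambda\}$ within distance $4\Lambda r_c(x)$. Let $P$ be a maximal subset of $\{r_c\le\Lambda\}$ with mutual distances at least $2$, and put $\rho=1+d(\cdot,P)$. Then $P$ is not empty and
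\begin{equation}\label{rho}
C^{-1}\rho\le1+r_c\le C\rho .
\end{equation}
This gives the pointwise bound in (1). By $\epsilon$-regularity and the compactness theorem, each ball $B(p,2\Lambda)$ with $p\in P$ has energy in $[c,C]$. Since $\rho^{-4}\le\sum_p(1+d(p,\cdot))^{-4}$, the energy of $M$ is comparable to $\#P$.

\begin{lem}\label{cores}
For all smooth vector fields $W$, all $p\in P$, $x\in M$ and $R\ge1$,
\begin{gather}
\int_{B(p,2\Lambda)}|W|^2\le C\int_{B(p,2\Lambda)}|\nabla W|^2,\label{local}\\
\int_M\rho^{-9}|W|^2\le C\int_M|\nabla W|^2,\label{hardy}\\
\int_{B(x,R)}\rho^{-4}\le CR^2 .\label{crude}
\end{gather}
\end{lem}

\begin{proof}
If \eqref{local} fails, we find balls $B(p_i,2\Lambda)$ and fields with $\|W_i\|_2=1$ and $\|\nabla W_i\|_2\to0$ on them. By the Kato and Poincar\'e inequalities, $|W_i|$ subconverges in $L^2$ to a nonzero constant. So $W_i$ subconverges to a nonzero parallel field on the regular part of the limit ball. By Lemma \ref{parallel}, this ball is flat and the convergence is smooth. This contradicts $r_c(p_i)\le\Lambda$.

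Let $s\ge2\Lambda$, put $\mathcal E=\int_{B(p,s)}|\nabla W|^2$, and let $m$ be the mean of $|W|$ on $B(p,s)$. Then $\int_{B(p,s)}(|W|-m)^2\le Cs^2\mathcal E$. With \eqref{local}, this gives $m^2\le Cs^2\mathcal E$, hence $\int_{B(p,s)}|W|^2\le Cs^5\mathcal E$. A point lies in at most $Cs^3$ of these balls, so $\int_{\{\rho\le s\}}|W|^2\le Cs^8\int_M|\nabla W|^2$. Summing over dyadic values of $s$ gives \eqref{hardy}.

By Lemma \ref{parallel} and compactness, there is $L=L(A,B)$ such that no point of $\bigcup_pB(p,1)$ is the midpoint of a minimizing segment of length $2L$. So, in polar coordinates $(t,\theta)$ at $x$, the points of this union with $t\ge L$ lie within $L$ of the cut value. By Bishop's theorem, the volume density $j$ satisfies $j(t,\theta)\le\frac4t\int_0^tj(\cdot,\theta)$ before the cut value. Hence, for $R\ge2L$, the union meets $B(x,R)\setminus B(x,R/2)$ in a set of volume at most $8LR^{-1}\vol B(x,R)$. It follows that $\#(P\cap B(x,2R))\le CR^2$. Finally, on $B(x,R)$ we have $\rho^{-4}\le R^{-4}+\sum_{p\in B(x,2R)}(1+d(p,\cdot))^{-4}$, which gives \eqref{crude}.
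\end{proof}

We record one more inequality. If $w$ is a function, $Xw$ has zero mean on each orbit, and $X(Xw)=\nabla^2w(X,X)+dw(\nabla_XX)$. Wirtinger's inequality on the orbits therefore gives, for every invariant set $E\subset\Omega$,
\begin{equation}\label{wirt}
\int_E(vw)^2\le C\int_E\big(|\nabla^2w|^2+\rho^{-2}|\nabla w|^2\big).
\end{equation}

\section{Counting the cores.}

\subsection{An entropy formula.}

Fix $x\in M$ and let $u=e^{-f}$ be the heat kernel with pole $x$, at time $t\ge1$. With $d=d(x,\cdot)$, the standard estimates \cite{LY,Kot} read
\begin{equation}\label{heat}
\begin{gathered}
C^{-1}t^{-3/2}e^{-d^2/3t}\le u\le Ct^{-3/2}e^{-d^2/5t},\qquad t|\nabla f|^2\le C(1+d^2/t),\\
t|\partial_tu|+t^{3/2}|\nabla\partial_tu|\le Ct^{-3/2}.
\end{gathered}
\end{equation}
Put $S(t)=\int fu$ and $D(t)=\int|\nabla^2f|^2u$. Then
$$S'=\int|\nabla f|^2u=\int(\Delta f)u\le C/t,$$
and Bochner's formula gives $S''=-2D$ \cite{Ni}. In particular $\int_T^{2T}D\le C/T$. Define
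$$\NN_x=S-\tfrac32\log(4\pi et),\qquad\BB_x=\int u\log\ell,\qquad\WW_x=(t\NN_x)'-2\BB_x .$$
By \eqref{heat}, these three functions are bounded by $C$ on $[1,\infty)$. The function $\WW_x$ is L.~Ni's entropy, up to sign, normalized for dimension three and corrected by the length of the fibers. C.~Li and R.~Li \cite[Proposition 3.4]{LL} use a correction of the same kind, by a small scale entropy, on manifolds with positive scalar curvature. Put
$$J_x(t)=t\int\Big|\nabla^2f-\frac\Pi{2t}\Big|^2u+\int(vf)^2u .$$

\begin{prop}\label{entropy}
We have $\WW_x'=-2J_x+\varepsilon_x$, where $\int_T^\infty|\varepsilon_x|\le CT^{-1/4}$ for $T\ge1$. Consequently $\int_1^\infty J_x\le C$, and $\WW_x$ has a limit at infinity.
\end{prop}

\begin{proof}
Expanding the square, we find
$$J_x=tD-S'+\int\nabla^2f(v,v)\,u+\frac1{4t}\int|\Pi|^2u+\int(vf)^2u .$$
We have $u\nabla^2f(v,v)=u(vf)^2-\nabla^2u(v,v)$. By \eqref{killing} and \eqref{rho},
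$$-\int\nabla^2u(v,v)=\int\langle\nabla u,\dv(v\otimes v)\rangle=\BB_x'+\OO\Big(\int\rho^{-7}|\nabla u|\Big).$$
Moreover $|\Pi|^2=3+\OO(\rho^{-4})$ and $\WW_x'=-2tD+2S'-\frac3{2t}-2\BB_x'$. Therefore
$$|\varepsilon_x|\le C\Big(\frac1t\int\rho^{-4}u+\int(vf)^2u+\int\rho^{-7}|\nabla u|\Big).$$
By \eqref{crude} and \eqref{heat}, we have $\int\rho^{-4}u\le Ct^{-1/2}$ and $\int|\nabla f|^4u\le Ct^{-2}$. So $\int|\nabla^2\sqrt u|^2\le C(D+t^{-2})$. Apply \eqref{wirt} to $\sqrt u$ and \eqref{hardy} to $\nabla\sqrt u$. With the Cauchy--Schwarz inequality, they give
$$\int(vf)^2u\le C(D+t^{-5/4}),\qquad\int\rho^{-7}|\nabla u|\le Ct^{-1/4}(D+t^{-2})^{1/2}.$$
Thus $|\varepsilon_x|\le C(t^{3/4}D+t^{-5/4})$, whose integral over $[T,2T]$ is at most $CT^{-1/4}$.
\end{proof}

\subsection{The capacity of the cores.}

For a finite set $F\subset P$, let $\cp F$ be the infimum of $\int|\nabla\psi|^2$ over the compactly supported Lipschitz functions $\psi\ge0$ whose mean on $B(p,1)$ is at least $1$ for each $p\in F$. This set function is monotone and subadditive, and $\cp F\le C\,\#F$.

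\begin{prop}\label{wiener}
For every $x\in M$, $\ \sum_{j\ge0}2^{-j}\cp\big(P\cap B(x,2^j)\big)\le C$.
\end{prop}

\begin{proof}
By \eqref{heat}, there is a small $\kappa=\kappa(A,B)$ with the following property. If $1\le t\le2\kappa R^2$ and $f_0=\sup_{B(x,\sqrt t)}f$, then $f\ge f_0+2$ outside $B(x,R/2)$. For large $R$, put
$$F=\{p\in P:\ R\le d(x,p)<2R\},\qquad\delta=\int_{\kappa R^2}^{2\kappa R^2}J_x .$$
By subadditivity and Proposition \ref{entropy}, it is enough to prove that $\cp F\le CR\delta$.

Choose $t\in[\kappa R^2,2\kappa R^2]$ with $tJ_x(t)\le2\delta$. On $B(x,4R)$ we have $u\ge cR^{-3}$ and $|\nabla f|\le C/R$. In particular,
\begin{equation}\label{delta}
\int_{B(x,4R)}\big(|2t\nabla^2f-\Pi|^2+t(vf)^2\big)\le CR^3\delta .
\end{equation}
Let $F_1$ be the set of $p\in F$ such that $t|\nabla f|^2$ has mean at least $1$ on $B(p,1)$. By \eqref{local}, each such $p$ satisfies
$$\int_{B(p,2\Lambda)}|2t\nabla^2f-\Pi|^2\ge ct-C\ge cR^2 .$$
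These balls have bounded overlap, so $\cp F_1\le C\,\#F_1\le CR\delta$.

For the other cores, consider $\psi=(f-f_0-t|\nabla f|^2)_+$. It has mean at least $1$ on $B(p,1)$ for $p\in F\setminus F_1$, and it vanishes on $B(x,\sqrt t)$. Since
$$\nabla(f-t|\nabla f|^2)=(\Pi-2t\nabla^2f)\nabla f+(vf)v,$$
\eqref{delta} gives $\int_{B(x,4R)}|\nabla\psi|^2\le CR\delta$. The Poincar\'e inequality then gives $\int_{B(x,4R)}\psi^2\le CR^3\delta$. Cutting $\psi$ off between the radii $3R$ and $4R$, we get $\cp(F\setminus F_1)\le CR\delta$.
\end{proof}

Lemma \ref{count}, in Appendix A, converts this estimate into
\begin{equation}\label{potential}
\sum_{p\in P}\frac1{1+d(x,p)}\le C\qquad\text{for all }x\in M .
\end{equation}
By $(V_3)$, we have $\int G(x,\cdot)(1+d(p,\cdot))^{-4}\le C(1+d(x,p))^{-1}$. Hence
\begin{equation}\label{rho4}
\int G(x,\cdot)\rho^{-4}\le C .
\end{equation}
Part (1) of the theorem follows. Indeed $|\Rm|^2\le C\rho^{-4}$ outside balls of bounded radius around the cores, and these balls have bounded energy.

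A connected subset of $\{\rho\le C\}$ with large diameter $L$ would make the sum \eqref{potential} at least $c\log L$ at its points. So the components of $M\setminus\Omega$ have bounded diameter.

\subsection{The metric on the base.}

Put $Q=\chi|\nabla X|^2+\rho^{-4}$. Then $|\nabla X|^2\le CQ$ on $\Omega$. Let $H_t$ be the heat semigroup and $G=\int_0^\infty H_t\,dt$ the Green operator. We have
$$\int_0^TH_t\Delta\ell^2\,dt=H_T\ell^2-\ell^2\le C .$$
With \eqref{killing} and \eqref{rho4}, this gives
\begin{equation}\label{GQ}
GQ\le C .
\end{equation}
The function $\ell^2+G\Delta\ell^2$ is then bounded and harmonic. So it is a constant, from which $\ell^2$ differs by at most $C\,GQ$. Now $H_TGQ(o)=\int_T^\infty H_tQ(o)\,dt$ tends to $0$. By \eqref{heat}, $\ell^2$ converges to this constant in the mean on $B(o,R)$. The constant is therefore $\ell_\infty^2$ for some $\ell_\infty\in[c,C]$. Applying dominated convergence to \eqref{GQ} and \eqref{potential} as well, we obtain, as $R\to\infty$,
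\begin{equation}\label{small}
\int_{B(o,R)}|\ell-\ell_\infty|=o(R^3),\qquad\int_{B(o,R)}Q=o(R),\qquad\#\big(P\cap B(o,R)\big)=o(R).
\end{equation}

Set $V=\ell_\infty^2/\bar g(X,X)$ and $\eta=\ell_\infty\,\bar g(X,\cdot)/\bar g(X,X)$. Define the metric $h$ on $Y$ by
$$\bar g=V\pi^*h+V^{-1}\eta^2 .$$
Then $|dV|^2+|d\eta|^2\le CQ$. Write $V=e^{-2\phi}$. For a horizontal vector $E$ and a unit vertical vector $N$, O'Neill's formulas give
\begin{align*}
\Ric_{\bar g}(E,E)&=\Ric_h(E,E)+(\Delta_h\phi)|E|_h^2-2\,d\phi(E)^2-\tfrac12V^{-2}|\iota_Ed\eta|_h^2,\\
V\Ric_{\bar g}(N,N)&=-\Delta_h\phi+\tfrac12V^{-2}|d\eta|_h^2 .
\end{align*}
We have $\Ric_{\bar g}=\OO(\rho^{-\infty})$, and $Y$ has dimension three. Eliminating $\Delta_h\phi$, we find
\begin{equation}\label{Rmh}
|\Rm_h|\le CQ .
\end{equation}
Together with \eqref{GQ} and \eqref{small}, this proves part (2).

\section{The cone at infinity.}

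Let $R_i\to\infty$. Let $M_i$ be the manifold $M$ with the metric $R_i^{-2}g$ and the measure $\mm_i=\vol_g/(\ell_\infty R_i^3)$. A subsequence of $(M_i,o)$ converges to an $\mathrm{RCD}(0,4)$ space $(Z,d,\mm,o)$, in which every ball of radius $s$ has measure comparable to $s^3$.

Unless otherwise stated, norms, integrals and the objects $r$, $v$, $\Pi$ now refer to $M_i$. The functions $\rho$, $\ell$, $Q$, $\NN$, $\BB$, $\WW$, $J$ keep their meaning. ``Locally'' means on balls of fixed radius around $o$, and constants may depend on this radius. By \eqref{small}, the functions $Q_i=R_i^2Q$, $\rho^{-1}$ and $\ell-\ell_\infty$ tend to $0$ in $L^1_{\rm loc}$.

We use four facts about $\mathrm{RCD}$ spaces.
\begin{itemize}
\item Heat flows converge strongly in $H^1$ under measured convergence. So do locally uniformly convergent functions with bounded gradients and Laplacians, in the local sense \cite{AH}.
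\item Heat kernels converge locally uniformly \cite{AHT}. By the Gaussian bounds, their entropies converge too.
\item An $\mathrm{RCD}(0,4)$ space which satisfies the weak Bochner inequality of dimension three is $\mathrm{RCD}(0,3)$ \cite{EKS}.
\item In an $\mathrm{RCD}(0,3)$ space, $\theta(z,s)=\mm(B(z,s))/\omega_3s^3$ is nonincreasing in $s$. If it is a constant $\theta$, the space is a metric measure cone with vertex $z$ \cite{DG}. Its heat kernel at $z$ is then $\theta^{-1}(4\pi t)^{-3/2}e^{-d(z,\cdot)^2/4t}$, so its entropy $\NN_z$ equals $\log\theta$.
\end{itemize}

\subsection{Dimension and density.}

\begin{lem}
The space $Z$ is $\mathrm{RCD}(0,3)$.
\end{lem}

\begin{proof}
Let $w$ and $\phi\ge0$ be images of bounded $L^2$ functions on $Z$ under the heat flow at a positive time. Approximating the initial data gives uniformly Lipschitz functions $w_i$ and $\phi_i\ge0$ on $M_i$. They converge strongly in $H^1$, and so do their Laplacians, which are uniformly bounded. Bochner's formula reads
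$$\int\phi_i|\nabla^2w_i|^2=\int\Big(\frac12|\nabla w_i|^2\Delta\phi_i-\phi_i\langle\nabla w_i,\nabla\Delta w_i\rangle\Big).$$
The right-hand side converges to the same expression on $Z$.

The Hessians are bounded in $L^2$, because $\|\nabla^2w_i\|_2=\|\Delta w_i\|_2$. So the rescaled form of \eqref{wirt} shows that $vw_i\to0$ in $L^2_{\rm loc}$. Also $|\dv(v\otimes v)|^2\le CQ_i$. Hence
$$\nabla^2w_i(v,v)=\dv\big((vw_i)v\big)-\langle\dv(v\otimes v),\nabla w_i\rangle$$
tends weakly to $0$, and $\langle\Pi,\nabla^2w_i\rangle$ tends weakly to $\Delta w$. We have $|\Pi|^2=3$ outside a set whose measure tends locally to $0$. By lower semicontinuity,
$$\liminf\int\phi_i|\nabla^2w_i|^2\ge\frac13\int\phi(\Delta w)^2 .$$
Letting the time of the heat flow tend to $0$ gives the weak Bochner inequality of dimension three.
\end{proof}

\begin{lem}\label{cone}
The space $Z$ is a metric measure cone with vertex $o$. Moreover, $\mm(B(z,s))\le\omega_3s^3$ for all $z\in Z$ and $s>0$.
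\end{lem}

\begin{proof}
The blow-ups and blow-downs of $Z$ at $z$ are cones. So the entropy $\NN^Z_z(t)$ tends to $\log\theta(z,0)$ as $t\to0$, and to $\log\theta(z,\infty)$ as $t\to\infty$. It is therefore enough to show that $\NN_o^Z$ is constant and that $\NN_z^Z\le0$. If $x_i\to z$, then for each $t>0$,
$$\NN_{x_i}(R_i^2t)\to\NN^Z_z(t)+\log\ell_\infty,\qquad\BB_{x_i}(R_i^2t)\to\log\ell_\infty .$$
By Proposition \ref{entropy} and \eqref{small}, $(t\NN_o)'=\WW_o+2\BB_o$ has a limit at infinity. Hence so has $\NN_o$, and $\NN^Z_o$ is constant.

Given $z$, choose $x_i\to z$ with $\rho(x_i)\to\infty$ and $\ell(x_i)\to\ell_\infty$. The unrescaled manifolds $(M,g,x_i)$ subconverge to a model $F_{\Theta,a}$ with $qa=\ell_\infty$. The entropy of this model tends to $\log a$ at infinity, since its blow-down is a cone of density $a$. The mean of $\WW_{x_i}+2\BB_{x_i}$ over $[T,2T]$ is $2\NN_{x_i}(2T)-\NN_{x_i}(T)$. Let $i\to\infty$ and then $T\to\infty$. The mean of $\WW_{x_i}$ over $[T,2T]$ tends to
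$$\log a-2\log\ell_\infty\le-\log\ell_\infty .$$
By Proposition \ref{entropy}, for each $\delta>0$ there is thus $T$ such that $\WW_{x_i}\le-\log\ell_\infty+\delta$ on $[2T,\infty)$ for large $i$. Integrating $(t\NN_{x_i})'$ up to $R_i^2t$, we get $\limsup\NN_{x_i}(R_i^2t)\le\log\ell_\infty$. This means that $\NN^Z_z(t)\le0$.
\end{proof}

Write $\mm=r^2dr\,d\sigma$, where $\sigma$ is a measure on $\{r=1\}$.

\subsection{Slicing between the cores.}

We now look for almost round surfaces in $Y$, equipped with $h_i=R_i^{-2}h$. This follows the slicing method of \cite{CCT,CN}. The fibers shrink to points in $M_i$, so it makes sense for points and measures on $Y$ to converge to points and measures on $Z$.

\begin{prop}\label{slice}
After extracting a subsequence and changing $R_i$ by bounded factors, there are closed two-orbifolds $\Sigma_i\subset(Y,h_i)$ with the following properties. Their singularities are cone points of bounded order. Over $\Sigma_i$, we have $r\to1$ and $\rho\to\infty$ uniformly. Their area measures converge weakly to $\sigma$. Finally, if $K$ denotes the Gauss curvature,
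$$\int_{\Sigma_i}\big(|K-1|+|V-1|\big)\longrightarrow0 .$$
\end{prop}

\begin{proof}
\emph{The slicing function.} Choose $t_i\in[R_i^2,2R_i^2]$ with $t_iJ_o(t_i)\to0$. Since $Z$ is a cone, we may assume that $R_i^2=t_i$. Put $w=4(f(\cdot,t_i)-f(o,t_i))$, the pole being $o$. Then $w\to r^2$ locally uniformly, and $w\ge cr^2-C$. By \eqref{heat} and the equation $\Delta f=\partial_tf+|\nabla f|^2$, we have locally
$$|\nabla w|+|\Delta w|\le C,\qquad|\nabla\Delta w|\le C(1+|\nabla^2w|).$$
Hence $|\nabla w|\to2r$ in $L^2_{\rm loc}$. The choice of $t_i$ gives $\nabla^2w-2\Pi\to0$ in $L^2_{\rm loc}$.

On $\Omega$, interior parabolic estimates on local covers give $|\nabla^kw|_g\le C_kR_i^{-1}r_c^{1-k}$ for $k\ge1$, in the unrescaled metric. By Lemma \ref{average}, $\bar w-w=R_i^{-1}\OO(\rho^{-\infty})$ in this metric. So, after rescaling, replacing $(g,w)$ by $(\bar g,\bar w)$ changes the first three derivatives of the function by $\OO(\rho^{-1})$, $\OO(Q_i^{1/2})$ and $\OO(Q_i)$ respectively.

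Now view $\bar w$ on $(Y,h_i)$. We have $\Delta_h\bar w=V\Delta_{\bar g}\bar w$ and $|dV|^2\le CQ_i$, and $V\to1$ in measure. Recalling \eqref{Rmh}, we find that on $\{1/2\le\bar w\le3\}\subset Y$ the gradient of $\bar w$ is bounded and
\begin{equation}\label{onY}
|\nabla^2\bar w-2h_i|^2+\big||\nabla\bar w|-2\sqrt{\bar w}\big|+|\Rm_{h_i}|=o(1),\qquad|\nabla\Delta\bar w|\le C+o(1).
\end{equation}
Here $o(1)$ denotes a function tending to $0$ in $L^1$.

\emph{Near critical points.} Put $n=\nabla\bar w/|\nabla\bar w|$. Apply Bochner's formula to $(|\nabla\bar w|^2+\epsilon)^{1/2}$ and let $\epsilon\to0$. In the sense of distributions, we get
$$\Delta|\nabla\bar w|\ge|\nabla\bar w||\nabla n|^2-|\nabla\Delta\bar w|-|\Ric_{h_i}||\nabla\bar w|,$$
where the first term on the right is taken to be $0$ at critical points. Test this against
$$\psi=\chi\,\psi_0(\bar w)\,(1-|\nabla\bar w|)_+,$$
where $\psi_0$ is a cutoff function supported in $[1/2,3]$ and equal to $1$ on $[1,2]$. By \eqref{onY}, the measure of $\{\psi>0\}$ tends to $0$. Also $|\nabla\psi|\le C(1+Q_i^{1/2}+|\nabla^2\bar w|)$. Therefore
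\begin{equation}\label{crit}
\int\psi\,|\nabla\bar w||\nabla n|^2\le\int_{\{\psi>0\}}\big(C+o(1)\big)\longrightarrow0 .
\end{equation}

\emph{Choice of the level.} The second fundamental form $\mathrm{II}$ of the level sets is the restriction of $\nabla^2\bar w/|\nabla\bar w|$, and $|\mathrm{II}|\le|\nabla n|$. Put
$$b_i=|\mathrm{II}-\bar w^{-1/2}\id|^2+|\Rm_{h_i}|+\big||\nabla\bar w|-2\sqrt{\bar w}\big|+|V-1| .$$
Use \eqref{crit} where $|\nabla\bar w|\le1/2$ and \eqref{onY} elsewhere. This shows that the integral of $b_i|\nabla\bar w|$ over $\{\chi=1,\ 1\le\bar w\le2\}$ tends to $0$.

Consider the function $\tilde w=w+\chi(\bar w-w)$ on $M_i$. Locally, its gradient is bounded and its Laplacian is bounded in $L^2$. By \eqref{small}, a fixed ball of $M_i$ contains $o(R_i)$ cores. So, if $L_i\to\infty$ slowly enough, the set $\tilde w(\{\rho\le L_i\})\cap[1,2]$ has measure tending to $0$.

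By the coarea formula and Sard's theorem, we can choose a regular value $s_i\in[1,2]$ outside this set such that $\Sigma_i=\pi(\{\tilde w=s_i\})$ satisfies $\int_{\Sigma_i}b_i\to0$. The gradient of $\bar w$ is tangent to the singular axes of $Y$, so $\Sigma_i$ has only cone points. Multiplying $R_i^2$ by $s_i$ and dividing $w$ by $s_i$, we may assume that $s_i=1$.

\emph{The area.} Let $\phi_i\ge0$ be uniformly Lipschitz functions on $M_i$, converging to $\phi$. Consider the flux
$$\mathcal F_i(s)=\int_{\{\tilde w<s\}}\dv(\phi_i\nabla\tilde w)\,d\mm_i .$$
For fixed $\delta$ and large $i$, its oscillation on $[1-\delta,1]$ is at most $C\sqrt\delta$. Its mean on this interval is
$$\frac1\delta\int_{\{1-\delta<\tilde w<1\}}\phi_i|\nabla\tilde w|^2d\mm_i\longrightarrow\frac1\delta\int_{\{1-\delta<r^2<1\}}4r^2\phi\,d\mm .$$
Hence $\mathcal F_i(1)\to2\int\phi\,d\sigma$. By the divergence theorem, $\mathcal F_i(1)$ equals $\int_{\Sigma_i}\bar\phi_i|\nabla\bar w|$, up to a factor tending to $1$. Since $\int_{\Sigma_i}\big||\nabla\bar w|-2\big|\to0$, the area measures converge to $\sigma$. In particular the areas are bounded, and the Gauss equation gives $\int_{\Sigma_i}|K-1|\to0$.
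\end{proof}

\subsection{Identification of the cone.}

By the Gauss--Bonnet formula, $\Sigma_i$ has a component with positive orbifold Euler characteristic when $i$ is large. By Lemma \ref{round}, in Appendix B, this component is $(\Sph^2,e^{2\phi_i}g_{\Sph^2})/\Gamma$ along a subsequence. Here $\Gamma\subset O(3)$ is finite and contains no reflection, and $e^{\phi_i}\to1$ in $L^2$.

Let $\iota_i:\Sph^2\to Y$ be the resulting map. For the quotient metric $Vh_i$, its differential has norm $V^{1/2}e^{\phi_i}$, which tends to $1$ in $L^2$. Take a dense sequence $(z_k)$ in $Z$ and points $x_{k,i}\to z_k$. Average the functions $d(x_{k,i},\cdot)$ over the fibers and compose them with $\iota_i$. Along a subsequence, they converge almost everywhere to $1$-Lipschitz functions on $\Sph^2$.

So $\iota_i$ converges almost everywhere to a $\Gamma$-invariant $1$-Lipschitz map $\iota:\Sph^2\to\{r=1\}$. It does not increase lengths, hence it is $1$-Lipschitz for the angular distance as well. By Proposition \ref{slice}, it pushes the area of $\Sph^2/\Gamma$ to a measure at most $\sigma$. The cone over $\iota$ is therefore a proper $1$-Lipschitz map
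$$\Phi:\R^3/\Gamma\to Z\qquad\text{with}\qquad\Phi_*\vol\le\mm .$$

\begin{lem}
The map $\Phi$ is an isometry, and $\Phi_*\vol=\mm$.
\end{lem}

\begin{proof}
Let $y$ be a regular point and $s$ be less than its injectivity radius. By Lemma \ref{cone},
$$\omega_3s^3=\vol B(y,s)\le\vol\Phi^{-1}\big(B(\Phi y,s)\big)\le\mm\big(B(\Phi y,s)\big)\le\omega_3s^3 .$$
So equality holds, and $\Phi_*\vol=\mm$ on $B(\Phi y,s)$. The open sets
$$\Phi^{-1}\big(B(\Phi y,s)\big)\setminus\bar B(y,s)\qquad\text{and}\qquad B(\Phi y,s)\setminus\Phi\big(\bar B(y,s)\big)$$
have measure zero, so they are empty. Let $T$ be the image of the singular set. We have shown that $\Phi$ is an injective local isometry from the regular set onto an open subset of $Z\setminus T$. This subset is also closed in $Z\setminus T$, because $\Phi$ is proper.

Since $\Gamma$ has no reflection, $T$ lies in finitely many rays. Hence $d(\cdot,T)^{-1}$ is locally integrable. By the segment inequality \cite{CC}, almost every pair of points of $Z$ is joined by a minimizing geodesic along which this function is integrable. Such a geodesic avoids $T$. So $Z\setminus T$ is connected, it is the image of the regular set, and $\Phi^{-1}$ is $1$-Lipschitz on it. The lemma follows by density.
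\end{proof}

Every cone at infinity is thus some $\R^3/\Gamma$ with its standard measure, and $(V_3)$ bounds $|\Gamma|$. There are finitely many such spaces. The set of cones at infinity is connected, because it is the limit set of a precompact continuous curve of pointed spaces. So it is a single point. This proves part (3) and completes the proof of the theorem.

\begin{rem}
Minerbe's statement is recovered as follows. Under his assumptions $P$ is finite, and $|\Rm|=\OO(r^{-3})$ by \cite{Min2}. Since $X$ is Killing up to $\OO(r^{-\infty})$, we get $\nabla^2X=\OO(r^{-3})$. By (3), every distant point is joined to infinity by a curve along which $r$ grows linearly. Integrating along these curves gives $\nabla X=\OO(r^{-2})$ and $V=1+\OO(r^{-1})$, and then $\Rm_h=\OO(r^{-4})$ by \eqref{Rmh}. There is no exceptional fiber far out, since a hyperk\"ahler model has $\Theta=\id$. So $h$ is ALE by \cite{BKN}.
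\end{rem}

\appendix

\section{Capacity and cardinality.}

Capacity can be much smaller than cardinality. The next lemma shows that this does not happen when the Wiener series is bounded at every point.

\begin{lem}\label{count}
The estimate of Proposition \ref{wiener} implies that $\#F\le C\cp F$ for every finite $F\subset P$. Consequently \eqref{potential} holds.
\end{lem}

\begin{proof}
Put $k(p,p')=(1+d(p,p'))^{-1}$. For a finite set $E\subset P$, put $U_E(p)=\sum_{p'\in E}k(p,p')$. We first claim that
\begin{equation}\label{caplow}
\cp E\ge c\sum_{p\in E}\frac1{U_E(p)} .
\end{equation}
Let $\mu$ be the measure which spreads the mass $a_p=1/U_E(p)$ uniformly over $B(p,1)$, for each $p\in E$. Using $2a_pa_{p'}\le a_p^2+a_{p'}^2$, we get
$$\iint G\,d\mu\,d\mu\le C\sum_{p,p'}a_pa_{p'}k(p,p')\le C\sum_pa_p .$$
A function $\psi$ which is admissible for $\cp E$ satisfies
$$\sum_pa_p\le\int\psi\,d\mu\le\|\nabla\psi\|_2\Big(\iint G\,d\mu\,d\mu\Big)^{1/2}.$$
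This proves \eqref{caplow}.

Now fix $F$. For $p\in F$, put
$$m_j(p)=2^{-j}\,\#\big(F\cap B(p,2^j)\big),\qquad N_j(p)=m_0(p)+\dots+m_j(p).$$
Then $N_0(p)=1$, and $U_E(p)\le2N_j(p)$ whenever $E\subset F\cap B(p,2^j)$. For $j\ge1$, the set $F\cap B(x,2^j)$ splits into at most $C$ subsets of diameter less than $2^{j-1}$. Applying \eqref{caplow} and monotonicity to each of them, we get
$$\cp\big(P\cap B(x,2^j)\big)\ge c\sum_{p\in F\cap B(x,2^j)}\frac1{N_{j-1}(p)} .$$
Multiply by $2^{-j}$ and sum over $j\ge1$ and $x\in F$. Proposition \ref{wiener} gives
$$C\,\#F\ge\sum_{p\in F}\sum_{j\ge1}\frac{m_j(p)}{N_{j-1}(p)}\ge\sum_{p\in F}\sum_{j\ge1}\log\frac{N_j(p)}{N_{j-1}(p)}=\sum_{p\in F}\log N_\infty(p).$$
So $U_F\le2N_\infty\le C$ on at least half of $F$, and \eqref{caplow} yields $\cp F\ge c\,\#F$. Inserting this in Proposition \ref{wiener}, we find $\sum_j2^{-j}\#(P\cap B(x,2^j))\le C$, which is \eqref{potential}.
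\end{proof}

\section{Almost round orbifolds.}

For smooth spheres, the following lemma is essentially due to Y.~Li, J.~Sun and H.~Tang \cite{LST}. We include the argument together with the reduction to that case.

\begin{lem}\label{round}
Let $\Sigma_i$ be closed connected Riemannian two-orbifolds with positive Euler characteristic, whose singularities are cone points of bounded order. Assume that $\int_{\Sigma_i}|K-1|\to0$. Then, along a subsequence, $\Sigma_i=(\Sph^2,e^{2\phi_i}g_{\Sph^2})/\Gamma$, where $\Gamma\subset O(3)$ is finite and contains no reflection, and $e^{\phi_i}\to1$ in $L^2$.
\end{lem}

\begin{proof}
Suppose that $\Sigma_i$ is not covered by $\Sph^2$. Then it is a sphere with two marked points of orders $1\le q_1<q_2$. Consider on $T\Sigma_i\oplus\R$ the metric connection
$$\nabla'_E(W,a)=\big(\nabla_EW+aE,\ Ea-\langle E,W\rangle\big).$$
Its curvature has norm $|K-1|$. Its holonomies along small circles around the marked points tend to rotations of angles $2\pi/q_1$ and $2\pi/q_2$. The circles bound a cylinder, so up to conjugation these rotations differ by at most $\int|K-1|$. This is impossible for large $i$. So $\Sigma_i=\Sph^2/\Gamma_i$, and $|\Gamma_i|$ is bounded because the cone orders are.

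On the covering spheres we still have $\int|K-1|\to0$, so their area tends to $4\pi$. By uniformization, write the metric as $e^{2\psi_i}|dz|^2$ on $\mathbb C$. After an affine change of $z$, every unit disc has area at most $1$, with equality for the disc centered at $0$.

On any unit disc, write $\psi_i=\psi_i'+\psi_i''$, where $\psi_i'$ vanishes on the boundary and $\psi_i''$ is harmonic. Since $\|\Delta\psi_i'\|_1\le1+o(1)$, the Brezis--Merle inequality \cite{BM} bounds $\int e^{8|\psi_i'|}$. The mean value property and the area bound show that $\psi_i''$ is bounded above on smaller discs. So $e^{2\psi_i}$ is bounded in $L^4_{\rm loc}$.

The normalization then gives $\psi_i\ge-C$ on a subset of definite measure of the central disc. Harnack's inequality along chains of discs shows that the harmonic parts are locally bounded. Hence $\psi_i$ is bounded in $W^{1,3/2}_{\rm loc}$. Along a subsequence, $e^{2\psi_i}\to e^{2\psi}$ in $L^1_{\rm loc}$, where $-\Delta\psi=e^{2\psi}$ and $\int e^{2\psi}\le4\pi$. By \cite{WCL}, $e^{2\psi}|dz|^2$ is a round metric, of area $4\pi$. So no area is lost at infinity. Taking this metric as $g_{\Sph^2}$, we have $e^{2\phi_i}\to1$ in $L^1$, hence $e^{\phi_i}\to1$ in $L^2$.

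The groups $\Gamma_i$ act conformally and preserve the area of $e^{2\phi_i}g_{\Sph^2}$. So they stay in a compact subset of the conformal group, and they subconverge to a subgroup $\Gamma$ of $O(3)$. Nearby homomorphisms from a finite group to a Lie group are conjugate by elements close to the identity. We may therefore assume that $\Gamma_i=\Gamma$. This group has no reflection because the singularities of $\Sigma_i$ are isolated.
\end{proof}

\begin{thebibliography}{ChCh}

\bibitem[AH]{AH} L. Ambrosio, S. Honda, \emph{New stability results for sequences of metric measure spaces with uniform Ricci bounds from below}, in Measure theory in non-smooth spaces, De Gruyter, 2017.

\bibitem[AHT]{AHT} L. Ambrosio, S. Honda, D. Tewodrose, \emph{Short-time behavior of the heat kernel and Weyl's law on $\mathrm{RCD}^*(K,N)$ spaces}, Ann. Global Anal. Geom. 53 (2018).

\bibitem[And]{And} M. Anderson, \emph{Convergence and rigidity of manifolds under Ricci curvature bounds}, Invent. Math. 102 (1990).

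\bibitem[AKL]{AKL} M. Anderson, P. Kronheimer, C. LeBrun, \emph{Complete Ricci-flat K\"ahler manifolds of infinite topological type}, Comm. Math. Phys. 125 (1989).

\bibitem[BKN]{BKN} S. Bando, A. Kasue, H. Nakajima, \emph{On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth}, Invent. Math. 97 (1989).

\bibitem[BM]{BM} H. Brezis, F. Merle, \emph{Uniform estimates and blow-up behavior for solutions of $-\Delta u=V(x)e^u$ in two dimensions}, Comm. Partial Differential Equations 16 (1991).

\bibitem[Bus]{Bus} P. Buser, \emph{A note on the isoperimetric constant}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).

\bibitem[CC]{CC} J. Cheeger, T. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996); \emph{On the structure of spaces with Ricci curvature bounded below I--III}, J. Differential Geom. 46 (1997) and 54 (2000).

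\bibitem[CCT]{CCT} J. Cheeger, T. Colding, G. Tian, \emph{On the singularities of spaces with bounded Ricci curvature}, Geom. Funct. Anal. 12 (2002).

\bibitem[CFG]{CFG} J. Cheeger, K. Fukaya, M. Gromov, \emph{Nilpotent structures and invariant metrics on collapsed manifolds}, J. Amer. Math. Soc. 5 (1992).

\bibitem[CN]{CN} J. Cheeger, A. Naber, \emph{Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. 182 (2015).

\bibitem[CT]{CT} J. Cheeger, G. Tian, \emph{Curvature and injectivity radius estimates for Einstein 4-manifolds}, J. Amer. Math. Soc. 19 (2006).

\bibitem[ChCh]{ChCh} G. Chen, X. Chen, \emph{Gravitational instantons with faster than quadratic curvature decay I}, Acta Math. 227 (2021).

\bibitem[CL1]{WCL} W. Chen, C. Li, \emph{Classification of solutions of some nonlinear elliptic equations}, Duke Math. J. 63 (1991).

\bibitem[CL2]{XCL} X. Chen, Y. Li, \emph{On the geometry of asymptotically flat manifolds}, Geom. Topol. 25 (2021).

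\bibitem[DG]{DG} G. De Philippis, N. Gigli, \emph{From volume cone to metric cone in the nonsmooth setting}, Geom. Funct. Anal. 26 (2016).

\bibitem[EKS]{EKS} M. Erbar, K. Kuwada, K.-T. Sturm, \emph{On the equivalence of the entropic curvature-dimension condition and Bochner's inequality on metric measure spaces}, Invent. Math. 201 (2015).

\bibitem[Hat]{Hat} K. Hattori, \emph{The nonuniqueness of the tangent cones at infinity of Ricci-flat manifolds}, Geom. Topol. 21 (2017).

\bibitem[KZ]{KZ} B. Kong, X. Zhu, \emph{Positive scalar curvature and volume growth}, arXiv:2608.14438.

\bibitem[Kot]{Kot} B. Kotschwar, \emph{Hamilton's gradient estimate for the heat kernel on complete manifolds}, Proc. Amer. Math. Soc. 135 (2007).

\bibitem[LL]{LL} C. Li, R. Li, \emph{Sharp asymptotics and rigidity of Gromov's conjecture of volume growth}, arXiv:2612.22568.

\bibitem[LZ]{LZ} M. Li, R. Zhang, \emph{On the structure and asymptotic geometry of gravitational instantons}, arXiv:2612.10407.

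\bibitem[LY]{LY} P. Li, S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. 156 (1986).

\bibitem[LST]{LST} Y. Li, J. Sun, H. Tang, \emph{Metrics on a surface with bounded total curvature}, arXiv:1911.02856.

\bibitem[Min]{Min} V. Minerbe, \emph{On some asymptotically flat manifolds with non maximal volume growth}, arXiv:0709.1084.

\bibitem[Min2]{Min2} V. Minerbe, \emph{Weighted Sobolev inequalities and Ricci flat manifolds}, Geom. Funct. Anal. 18 (2009).

\bibitem[Ni]{Ni} L. Ni, \emph{The entropy formula for linear heat equation}, J. Geom. Anal. 14 (2004).

\bibitem[Oz]{Oz} T. Ozuch, \emph{Energy and topology of Ricci-flat 4-manifolds}, arXiv:2611.33132.

\bibitem[SZ]{SZ} S. Sun, R. Zhang, \emph{Collapsing geometry of hyperk\"ahler 4-manifolds and applications}, Acta Math. 233 (2024).

\end{thebibliography}

\end{document}
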